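\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\w{\omega}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\disc}{disc}

\title{Quartic threefolds and a sextic double solid with odd torsion order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A very general quartic threefold or sextic double solid is not stably rational, because no odd multiple of its diagonal decomposes. We show that this obstruction does not extend to all smooth members of either family. We give a two-dimensional family of smooth quartic threefolds and a smooth sextic double solid on which three times the diagonal decomposes. It follows that no prime divides the torsion order of every smooth quartic threefold. The proofs use quotients by abelian $3$-groups and discriminants of binary cubics.
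\end{abstract}

\section{Introduction}
Let $V$ be a smooth connected projective variety of dimension $n$ over $\C$. Fix a point $x_0\in V(\C)$, and let $\delta$ be the generic point of $V$, regarded as a point over $\C(V)$. For a field $F\supset\C$, write $A_0(V_F)$ for the subgroup of classes of degree zero in $\CH_0(V_F)$. For a positive integer $N$ the following conditions are equivalent (see \cite{CL,Kahn}):
\begin{enumerate}
\item $N\cdot A_0(V_F)=0$ for every field $F\supset\C$.
\item $N(\delta-x_0)=0$ in $\CH_0(V_{\C(V)})$.
\item $N\Delta_V=N(V\times x_0)+Z$ in $\CH_n(V\times V)$, where $Z$ is supported on $D\times V$ for a proper closed subset $D\subset V$.
\end{enumerate}
The least such $N$ is \emph{the torsion order} $\Tor(V)$. It is a stable birational invariant, so stably rational varieties have torsion order $1$.

Smooth quartic threefolds are irrational by the theorem of Iskovskikh and Manin \cite{IM}. The same holds for smooth \emph{sextic double solids}, that is, double covers of $\PP^3$ branched in a smooth sextic surface \cite{Isk}. Both are in fact birationally superrigid. It is not known whether all of them are stably irrational.

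For very general members this was proved with the specialization method of Voisin \cite{V1}. Quartics were treated by Colliot-Th\'el\`ene and Pirutka \cite{CTP} and by Totaro \cite{Totaro}, and sextic double solids by Beauville \cite{Beauville}. See \cite{BBPZ,V3} for recent developments. The obstruction in \cite{CTP,Beauville} is a Brauer class of order $2$ on a degeneration, and in \cite{Totaro} it is a differential form in characteristic $2$. What these arguments show is that the torsion order is even. This raises the following question, a positive answer to which would make every smooth member stably irrational:
\begin{quote}
Is the torsion order of every smooth quartic threefold, or of every smooth sextic double solid, even?
\end{quote}

The closest earlier results concern cubic threefolds, whose torsion order divides $2$. Voisin \cite{V2} and Colliot-Th\'el\`ene \cite{CT} found smooth cubic threefolds of torsion order $1$, and Tschinkel and Zhang \cite{TZ} found stably rational ones. The idea of removing $2$-torsion by means of symmetries of order $3$ is present in \cite{V2,CT}. We know of no earlier example of odd torsion order among smooth quartic threefolds or sextic double solids.

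\section{Statement of the main results}
The answer to the question is negative for both families. For $a,b\in\C$, let $X_{a,b}\subset\PP^4$ be the quartic threefold
$$x^3y+z^3w+u(y^3+w^3)+u^4+au^2yw+by^2w^2=0.$$

\begin{theorem}
\label{th:quartic}
If $X_{a,b}$ is smooth, then $\Tor(X_{a,b})$ divides $3$. The threefold $X_{0,1}$ is smooth, and the smooth $X_{a,b}$ form a two-dimensional family in the moduli space of quartic threefolds.
\end{theorem}

Put $\lambda=(1+\sqrt5)/4$, and let $S\subset\PP(1,1,1,1,3)$ be the sextic double solid
$$w^2=x^6+y^6+z^6-u^6+\lambda(x^3+y^3+z^3+u^3)^2.$$

\begin{theorem}
\label{th:sextic}
The threefold $S$ is smooth, and $\Tor(S)$ divides $3$.
\end{theorem}

In particular, unramified cohomology with coefficients of order prime to $3$ does not distinguish these threefolds from $\PP^3$, even after an extension of the ground field.

\begin{corollary}
\label{cor:unramified}
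Let $V$ be $S$ or a smooth $X_{a,b}$, and let $m$ be prime to $3$. For every field $F\supset\C$ and every $i\ge0$, the map $H^i(F,\Z/m)\to H^i_{\rm nr}(F(V)/F,\Z/m)$ is an isomorphism.
\end{corollary}

We will also check that the torsion order of the Fermat quartic threefold divides $8$, which is much easier. Together with Theorem \ref{th:quartic} this gives:

\begin{corollary}
\label{cor:gcd}
No prime divides the torsion order of every smooth complex quartic threefold.
\end{corollary}

We do not decide whether the torsion orders in Theorems \ref{th:quartic} and \ref{th:sextic} are equal to $1$ or to $3$. Thus the stronger question, whether some smooth member of these families has an integral decomposition of the diagonal, is not settled here.

Section \ref{sec:quotients} reduces both theorems to a study of quotients by small groups. Section \ref{sec:cubics} treats the two kinds of conic bundles to which this reduction leads. The theorems are proved in Section \ref{sec:proofs}. Throughout, $\w=e^{2\pi i/3}$.

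\section{Zero-cycles on quotients}
\label{sec:quotients}
Let $\ell$ be a prime. We call an integral complex variety \emph{$\ell$-primary} if a smooth projective model $V$ of it satisfies $A_0(V_F)\otimes\Z[1/\ell]=0$ for every field $F\supset\C$. This property depends only on the function field, and stably rational varieties have it. If $\Tor(V)$ is finite, then $V$ is $\ell$-primary exactly when $\Tor(V)$ is a power of $\ell$.

The next lemma collects two standard transfer arguments.

\begin{lemma}
\label{lemma:transfer}
A variety $V$ is $\ell$-primary in each of the following cases:
\begin{enumerate}
\item There is a dominant rational map $V'\dashrightarrow V$ of degree $\ell$, where $V'$ is $\ell$-primary.
\item A finite abelian $\ell$-group $G$ acts faithfully on $V$, and every character of $G$ is trivial on some subgroup $H$ such that $V/H$ is $\ell$-primary.
\end{enumerate}
\end{lemma}

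\begin{proof}
\begin{enumerate}
\item We may assume that the map is a morphism $\pi$ of smooth projective varieties. Then multiplication by $\ell$ on $A_0(V_F)$ equals $\pi_*\pi^*$, so it factors through $A_0(V'_F)$.

\item We may assume that $V$ is smooth and projective and that $G$ acts regularly. Put $M=A_0(V_F)\otimes\Z[1/\ell,\zeta]$, where $\zeta$ is a primitive root of unity of order $|G|$. It suffices to show that $M=0$. Since $|G|$ is invertible, $M$ is the direct sum of its eigenspaces $M_\chi$.

Fix $\chi$, and let $H\subset\ker\chi$ be as in the statement. Let $W$ be a smooth projective model of $V/H$. Replacing $V$ by an $H$-equivariant resolution of the graph of $V\dashrightarrow W$, which does not change the $H$-module $M$, we get an $H$-invariant morphism $\pi\colon V\to W$. Over a dense open set $U\subset W$ it is an \'etale Galois cover with group $H$. Every zero-cycle on $V_F$ is rationally equivalent to one supported over $U$. Hence $\pi^*\pi_*=\sum_{h\in H}h_*$ on $\CH_0(V_F)$.

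The left side vanishes on $M$, because $W$ is $\ell$-primary. The right side acts on $M_\chi$ as the unit $|H|$. So $M_\chi=0$.\qedhere
\end{enumerate}
\end{proof}

In particular, a variety with a faithful action of $(\Z/3)^2$ is $3$-primary as soon as its quotients by the four subgroups of order $3$ are.

To pass from a power of $3$ to $3$ itself, we use the argument of Roitman \cite{Roitman} with lines of high contact. The first statement below is a special case of a bound in \cite{CL}.

\begin{lemma}
\label{lemma:bound}
\begin{enumerate}
\item The torsion order of a smooth quartic threefold divides $24$.
\item The torsion order of a smooth sextic double solid divides $120$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the threefold and put $F=\C(V)$. Since $V$ is rationally connected, every zero-cycle of degree $d$ defined over $\C$ is equivalent to $dx_0$. We use intersection with Cartier divisors as in \cite[Chapter 2]{Fulton}, so the intersections below need not be proper.
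\begin{enumerate}
\item In affine coordinates over $F$ centered at $\delta$, the equation of $V$ is $h_1+h_2+h_3+h_4=0$, with $h_i$ homogeneous of degree $i$. The scheme $\{h_1=h_2=h_3=0\}\subset\PP^3_F$ carries a zero-cycle of degree $6$. A closed point of this scheme, with residue field $F'$, gives a line in $\PP^4_{F'}$ whose intersection class with $V$ is $4\delta$. This line is rationally equivalent to a line defined over $\C$, so $4(\delta-x_0)=0$ over $F'$. Taking norms gives $24(\delta-x_0)=0$ over $F$.

\item The threefold $V=\{w^2=g\}$ is a divisor in the total space $N$ of $\mathcal O_{\PP^3}(3)$. Take affine coordinates on $\PP^3_F$ centered at the image of $\delta$, and scale $w$ so that $w(\delta)=1$. Let $c$ be the Taylor polynomial of degree $3$ of $\sqrt g$, with $c(0)=1$. Then $g=c^2+h_4+h_5+h_6$, with $h_i$ homogeneous of degree $i$.

The scheme $\{h_4=h_5=0\}\subset\PP^2_F$ carries a zero-cycle of degree $20$. A closed point of it, with residue field $F'$, gives a line in $\PP^3_{F'}$. The section $w=c$ over this line is a curve in $N_{F'}$ whose intersection class with $V$ is $6\delta$. The group $\CH_1(N_{F'})\simeq\CH_0(\PP^3_{F'})$ is generated by a fibre defined over $\C$. So $6(\delta-x_0)=0$ over $F'$, and $120(\delta-x_0)=0$ over $F$.\qedhere
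\end{enumerate}
\end{proof}

\section{Binary cubics}
\label{sec:cubics}
Let $c=A\theta^3+B\theta^2+C\theta+D$ be a cubic polynomial over a field of characteristic zero. Its Hessian is
$$H=(B^2-3AC)\theta^2+(BC-9AD)\theta+(C^2-3BD).$$
There is a further covariant $J$, of degree at most $3$ in $\theta$, which satisfies Cayley's syzygy
\begin{equation}
\label{eq:syzygy}
J^2+27\disc(c)\,c^2=4H^3
\end{equation}
(see \cite[Chapter 24]{Mordell}). At a root $\theta_0$ of $c$ we have $H(\theta_0)=c'(\theta_0)^2$, as one sees by translating $\theta_0$ to $0$. So if $c$ has three distinct roots, then $J$ vanishes at none of them, and the rational function $J/c$ has degree $3$.

Classically, \eqref{eq:syzygy} is used to map the curve $\tau^3=c(\theta)$ to an elliptic curve with $j=0$. We will apply this map to a cubic chosen as follows.

\begin{lemma}
\label{lemma:pencil}
Let $f\in\C[t]$ be squarefree of degree $4$. There are $c_0,c_1\in\C[\theta]$ with $\deg c_0=3$ and $\deg c_1\le3$ such that $-27\disc(c_0+tc_1)=f(t)$.
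\end{lemma}

\begin{proof}
Assign the transpositions $(12),(12),(23),(23)$ to the four roots of $f$. By the Riemann existence theorem they define a connected triple cover of the $t$-line, which has genus $0$. Choose a coordinate $\theta$ on it whose pole does not lie over $t=0$. The cover is then given by $t=-c_0(\theta)/c_1(\theta)$, with $c_0,c_1$ coprime and of the required degrees.

The polynomial $\disc(c_0+tc_1)$ is nonzero, has degree at most $4$, and vanishes at the roots of $f$. So it is a constant multiple of $f$. Multiplying $c_0$ and $c_1$ by a common scalar adjusts the constant.
\end{proof}

For $f\in\C[t]$, let $Y_f\subset\mathbb A^4$ be the threefold with coordinates $t,\eta,p,\xi$ and equation
\begin{equation}
\label{eq:Yf}
\xi^2-1=p^3\bigl(\eta^2-t^4f(t)\bigr).
\end{equation}
The following statement is the main step in the proof of Theorem \ref{th:quartic}.

\begin{proposition}
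\label{prop:degree3}
If $f$ is squarefree of degree $4$, then there is a dominant rational map $\PP^3\dashrightarrow Y_f$ of degree $3$. In particular, $Y_f$ is $3$-primary.
\end{proposition}

\begin{proof}
Take $c_0,c_1$ from Lemma \ref{lemma:pencil}, and consider the cubic $c=t(c_0+tc_1)$ over $\C(t)$. It satisfies $-27\disc(c)=t^4f(t)$. Let $H$ and $J$ be its covariants. The substitution $\eta=J/c$ makes $\C(t,\theta,p)$ an extension of degree $3$ of $\C(t,\eta,p)$. The field $\C(Y_f)$ is a quadratic extension of $\C(t,\eta,p)$. So the composite field $L=\C(t,\theta,p,\xi)$ has degree $3$ over $\C(Y_f)$. We claim that $L$ is purely transcendental over $\C$.

By \eqref{eq:syzygy} we have $\eta^2-t^4f=4H^3/c^2$. Put $\tilde p=\sqrt[3]{4}\,pH/c$. Then $L=\C(t,\theta,\tilde p,\xi)$, and \eqref{eq:Yf} becomes
$$\xi^2-1=\tilde p^{\,3}\,t\,\bigl(c_0(\theta)+tc_1(\theta)\bigr).$$
Over the field $\C(\theta,\tilde p)$ this is a smooth conic in the variables $\xi,t$. It has the rational point $(\xi,t)=(1,0)$, which proves the claim. The last assertion follows from Lemma \ref{lemma:transfer}.
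\end{proof}

\begin{remark}
This construction has a Hodge-theoretic meaning, which the proofs do not use. The threefold $Y_f$ is birational to $(E\times T)/\mu_3$, where $E$ is the elliptic curve with $j=0$ and $T$ is the K3 surface $\tau^3=\eta^2-t^4f(t)$. Its third cohomology thus involves a half twist, in the sense of van Geemen \cite{vG}, of the transcendental lattice of $T$, viewed as a hermitian lattice over $\Z[\w]$. The proof replaces $T$ by its triple cover $\tau^3=t(c_0+tc_1)$. That surface is itself birational to a quotient $(E\times C)/\mu_3$, where $C$ is a cyclic triple cover of the $\theta$-line. So the half twist comes from the curve $C$.
\end{remark}

For Theorem \ref{th:sextic} we need the following result of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer.

\begin{theorem}[{\cite[Th\'eor\`eme 1]{BCSS}}]
\label{th:BCSS}
Let $K$ be a field of characteristic zero, and let $P\in K[x]$ be an irreducible cubic whose discriminant $d$ is not a square in $K$. Then the surface $y^2-dz^2=P(x)$ is stably rational over $K$.
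\end{theorem}

Recall that $\lambda=(1+\sqrt5)/4$. The number $\varphi=2\lambda$ satisfies $\varphi^2=\varphi+1$ and $\varphi^2+\varphi^{-2}=3$. Define
\begin{align*}
\alpha(s)&=s^2+1+\lambda(s+1)^2,\\
P_r(s)&=(s+r)\alpha(s)-\lambda(s-r)(s^2+1)\\
&=s(s^2+\varphi s+1)+r(\varphi^2s^2+\varphi s+\varphi^2).
\end{align*}
The two roots of $\alpha$ are not real, so they are distinct and nonzero. We need three facts about the pencil of cubics $P_r$.

\begin{lemma}
\label{lemma:golden}
\begin{enumerate}
\item We have $(s-r)P_r(s)=R^2-\alpha(r)\alpha(s)$, where $R=s^2+1+\lambda(s+1)(r+1)$.
\item The discriminant of $P_r$ is a nonzero constant multiple of $\alpha(r)(r-\varphi^{-5})^2$.
\item If $r=v^3$, then $P_r$ is irreducible over $\C(v)$, with Galois group $S_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Since $R=\alpha(s)-\lambda(s+1)(s-r)$ and $\alpha(s)-\alpha(r)=(s-r)\bigl(s+r+\lambda(s+r+2)\bigr)$, we get
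$$\frac{R^2-\alpha(r)\alpha(s)}{s-r}=\alpha(s)\bigl(s+r-\lambda(s-r)\bigr)+\lambda^2(s+1)^2(s-r)=P_r(s).$$

\item The discriminant is a polynomial of degree at most $4$ in $r$. It is nonzero, because $P_0=s(s^2+\varphi s+1)$ has distinct roots. If $\alpha(r)=0$, then $(s-r)P_r(s)$ is a square by the first statement, so $P_r$ has a multiple root. For $r=\varphi^{-5}$ we have
$$P_r=s^3+(\varphi+\varphi^{-3})s^2+(1+\varphi^{-4})s+\varphi^{-3}=(s+\varphi^{-1})^3.$$
The discriminant of $s^3+Bs^2+Cs+D$ has no constant or linear terms in $B,C,D$. So $\disc P_r$ vanishes to order at least $2$ at $r=\varphi^{-5}$. This accounts for four zeros.

\item The polynomial $P_r(s)$ is linear in $r$, and its two coefficients are coprime in $\C[s]$. Hence it is irreducible over $\C(r)$. By the second statement its Galois group over $\C(r)$ is $S_3$. Since $S_3$ has no quotient of order $3$, the splitting field is linearly disjoint from the cyclic cubic extension $\C(v)$.\qedhere
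\end{enumerate}
\end{proof}

\begin{proposition}
\label{prop:golden}
Put $r=v^3$. The threefold with coordinates $v,s,\xi,\eta$ and equation
$$\xi^2-\alpha(s)\eta^2=(s-r)P_r(s)$$
is stably rational.
\end{proposition}

\begin{proof}
Put $K=\C(v)$. Over $K(s)$, the equation defines the conic of the quaternion algebra $\bigl(\alpha(s),(s-r)P_r\bigr)$. By the first statement of Lemma \ref{lemma:golden}, the algebra $\bigl(\alpha(r)\alpha(s),(s-r)P_r\bigr)$ is split. So our threefold is birational over $K(s)$ to
$$\xi^2-\alpha(r)\eta^2=(s-r)P_r(s).$$
Substitute $s=r+1/x$ and multiply by $x^4$. We obtain the surface $y^2-\alpha(r)z^2=\widetilde P(x)$ over $K$, where $\widetilde P(x)=x^3P_r(r+1/x)$. The cubic $\widetilde P$ is irreducible and has the same splitting field as $P_r$. By Lemma \ref{lemma:golden} its discriminant equals $\alpha(r)$ up to a square, and is not a square. By Theorem \ref{th:BCSS} the surface is stably rational over $K$, and $K$ is rational over $\C$.
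\end{proof}

\section{The quartic and the double solid}
\label{sec:proofs}
We identify fixed fields in the following way. Suppose that a group $H$ acts faithfully on a field $L$, that a subfield $L_0$ is fixed by $H$, and that $L$ is generated over $L_0$ by an element whose $|H|$-th power lies in $L_0$. Then $L_0=L^H$.

Put
$$g(y,w)=1+ayw+by^2w^2+y^3+w^3.$$
In the chart $u=1$, the threefold $X_{a,b}$ is given by $x^3y+z^3w+g=0$. Let $Y\subset\mathbb A^4$ be the threefold
\begin{equation}
\label{eq:Y}
\xi^2-1=p^3\,yw\,g(y,w).
\end{equation}

\begin{proposition}
\label{prop:Y}
If $X_{a,b}$ is smooth, then $Y$ is $3$-primary.
\end{proposition}

\begin{proof}
A singular point of the plane quartic $X_{a,b}\cap\{x=z=0\}$ is a singular point of $X_{a,b}$. So this plane quartic is smooth. In particular the affine curve $g=0$ is smooth. Also $b\ne0$, since otherwise the plane quartic contains the line $u=0$.

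The group $(\Z/3)^2$ acts on $Y$ with generators
$$\sigma\colon p\mapsto\w p,\qquad \rho\colon(y,w)\mapsto(\w y,\w^2w).$$
By Lemma \ref{lemma:transfer} it is enough to treat the four subgroups of order $3$. The involution $y\leftrightarrow w$ of $Y$ conjugates $\langle\rho\sigma\rangle$ to $\langle\rho\sigma^2\rangle$, which leaves three cases.
\begin{enumerate}
\item \emph{The subgroup $\langle\sigma\rangle$.} The fixed field is $\C(y,w,\xi)$, so the quotient is rational.

\item \emph{The subgroup $\langle\rho\sigma^2\rangle$.} The fixed field is generated by $t=yw$, $W=w^3$, $py$ and $\xi$. Put $q(t)=1+at+bt^2$. Then $gW=W^2+qW+t^3$, and
$$p^3ywg=\frac{(py)^3}{t^2}\,(W^2+qW+t^3)=\frac14\Bigl(\frac{py}{t^2}\Bigr)^3\bigl(\eta^2-t^4f_1(t)\bigr),$$
where
$$\eta=t^2\bigl(2W+q(t)\bigr),\qquad f_1(t)=q(t)^2-4t^3.$$
So the quotient is birational to $Y_{f_1}$.

\item \emph{The subgroup $\langle\rho\rangle$.} The fixed field is generated by $s=yw$, $t=y^2/w$, $p$ and $\xi$. We have $y^3=st$ and $w^3=s^2/t$. Hence
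$$p^3ywg=(ps)^3\Bigl(\frac1{s^2}+\frac{a+t}{s}+b+\frac1t\Bigr)=\frac14\Bigl(\frac{ps}{t^2}\Bigr)^3\bigl(\eta^2-t^4f_2(t)\bigr),$$
where
$$\eta=t^3\Bigl(\frac2s+a+t\Bigr),\qquad f_2(t)=t\bigl(t(t+a)^2-4bt-4\bigr).$$
So the quotient is birational to $Y_{f_2}$.
\end{enumerate}

Both $f_1$ and $f_2$ have degree $4$. By Proposition \ref{prop:degree3}, it remains to check that they are squarefree. Suppose that $t_0$ is a multiple root of $f_i$. Then $t_0\ne0$, because $f_1(0)=1$ and $f_2'(0)=-4$. The function $\eta^2-t^4f_i(t)$ and its differential vanish at the point $(t,\eta)=(t_0,0)$.

We claim that this point is the image of a point $(y_0,w_0)$ with $y_0w_0\ne0$. For $i=1$ we need $W=-q(t_0)/2$ to be nonzero, which follows from $q(t_0)^2=4t_0^3$. For $i=2$ we need $1/s=-(a+t_0)/2$ to be nonzero. The derivative of $f_2/t^2=(t+a)^2-4b-4/t$ vanishes at $t_0$, so $a+t_0=-2/t_0^2$. This proves the claim.

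On the torus $yw\ne0$, the function $\eta^2-t^4f_i(t)$ equals $g$ times a unit. So the curve $g=0$ is singular at $(y_0,w_0)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:quartic}]
Let $X=X_{a,b}$ be smooth. The group $(\Z/3)^2$ acts on $X$ with generators $\sigma_1\colon x\mapsto\w x$ and $\sigma_2\colon z\mapsto\w z$. We work in the chart $u=1$.

The fixed fields of $\sigma_1$ and $\sigma_2$ are $\C(z,y,w)$ and $\C(x,y,w)$. The fixed field of $\sigma_1\sigma_2$ is $\C(x/z,y,w)$, because $z^3=-g/\bigl((x/z)^3y+w\bigr)$. So these three quotients are rational. The fixed field of $\sigma_1\sigma_2^{-1}$ is generated by $y$, $w$ and
$$\xi=\frac{x^3y-z^3w}{g},\qquad p=-\sqrt[3]4\,\frac{xz}{g},$$
because $x^3=g(\xi-1)/(2y)$. These functions satisfy
$$\xi^2-1=-\frac{4x^3z^3yw}{g^2}=p^3ywg.$$
So the fourth quotient is birational to $Y$. By Proposition \ref{prop:Y} and Lemma \ref{lemma:transfer}, the threefold $X$ is $3$-primary. By Lemma \ref{lemma:bound} its torsion order divides $3$.

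Next we check that $X_{0,1}$ is smooth. At a singular point we have
$$x^2y=z^2w=0,\qquad 4u^3+y^3+w^3=0,$$
$$x^3+y(2w^2+3uy)=0,\qquad z^3+w(2y^2+3uw)=0.$$
If $x\ne0$, then $y=0$ and hence $x^3=0$. So $x=0$, and likewise $z=0$. If $y=0$, then $uw^2=4u^3+w^3=0$, and all coordinates vanish. The case $w=0$ is symmetric. If $yw\ne0$, then $2w^2=-3uy$ and $2y^2=-3uw$. This gives $u\neq0$, $yw=9u^2/4$ and $y^3=w^3=-27u^3/8$, which contradicts $4u^3+y^3+w^3=0$.

Finally we count moduli. Let $\Phi$ be the equation of a smooth $X_{a,b}$. It suffices to show that $u^2yw$ and $y^2w^2$ are linearly independent modulo the Jacobian ideal of $\Phi$. These monomials and $\Phi$ are invariant under
$$(x,y,z,w,u)\mapsto(\zeta x,\zeta^{-3}y,\zeta^{-1}z,\zeta^3w,u),\qquad\zeta=e^{2\pi i/9}.$$
The five eigenvalues are distinct, so the invariant quartics in the Jacobian ideal are spanned by $x\Phi_x,y\Phi_y,z\Phi_z,w\Phi_w,u\Phi_u$. The exponent vectors of $x^3y,z^3w,uy^3,uw^3,u^4$ are linearly independent. Hence every nontrivial combination of these five quartics involves one of these five monomials, and the independence follows.
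\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sextic}]
The equation of $S$ is $w^2=Q(x^3,y^3,z^3,u^3)$, where
$$Q(X,Y,Z,U)=X^2+Y^2+Z^2-U^2+\lambda(X+Y+Z+U)^2.$$
At a singular point of the branch surface, the cubes of the nonzero coordinates form a vector in the kernel of the corresponding principal submatrix of $Q$. Every principal minor of $Q$ has the form $\pm(1+k\lambda)$ with $k\in\Z$, and $\lambda$ is irrational. So $S$ is smooth.

The group $G=\mu_3^4/\mu_3$ acts faithfully on $S$ by scaling $x,y,z,u$. The quotient is the quadric $w^2=Q(X,Y,Z,U)$. A character $\chi$ of $G$ is a tuple in $(\Z/3)^4$ with sum zero. We verify the hypothesis of Lemma \ref{lemma:transfer} in two cases.
\begin{enumerate}
\item \emph{Some entry of $\chi$ is zero.} Then $\chi$ is trivial on the subgroup that scales the corresponding coordinate. Suppose that this coordinate is $x$; the other cases are the same. In the chart $u=1$, the fixed field is generated by $X=x^3,y,z,w$. The diagonal entries of $Q$ are nonzero. So, completing the square in $X$, we can write the equation as $(w-X')(w+X')=h(y,z)$, where $X'$ has degree $1$ in $X$. The fixed field is therefore $\C(y,z,w-X')$, and the quotient is rational.

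\item \emph{No entry of $\chi$ is zero.} Then two entries equal $1$ and two equal $-1$. The equation is symmetric in $x,y,z$, and $\chi$ and $\chi^{-1}$ have the same kernel. So we may assume that $\chi=(1,1,-1,-1)$. The function field of $S/\ker\chi$ is obtained from that of the quadric by adjoining $v=-xy/(zu)$.

Put $U=1$, $s=X/Z$ and $r=v^3$, so that $Y=-r/s$. The field is generated by $v,s,Z,w$, subject to
$$w^2=\alpha(s)Z^2+2\mu Z+\beta,$$
where $\mu=\lambda(s+1)(Y+1)$ and $\beta=Y^2-1+\lambda(Y+1)^2$. We compute
$$\alpha(s)\beta-\mu^2=(Y+1)\bigl((Y-1)\alpha(s)+\lambda(Y+1)(s^2+1)\bigr)=-\frac{(s-r)P_r(s)}{s^2}.$$
With $\xi=s(\alpha(s)Z+\mu)$ and $\eta=sw$, the equation becomes
$$\xi^2-\alpha(s)\eta^2=(s-r)P_r(s).$$
By Proposition \ref{prop:golden}, the quotient $S/\ker\chi$ is stably rational.
\end{enumerate}
So $S$ is $3$-primary. Its torsion order divides $120$ by Lemma \ref{lemma:bound}, and hence divides $3$.
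\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unramified}]
Evaluation at $x_0$ shows that the map is injective. Unramified classes pair with $\CH_0$ over every extension of $F$ (see \cite{Merkurjev}). Pairing an unramified class $\gamma$ with $3(\delta-x_0)=0$ over $F(V)$ gives $3(\gamma-\gamma(x_0))=0$. Since $m$ is prime to $3$, we get $\gamma=\gamma(x_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gcd}]
By Theorem \ref{th:quartic} and Lemma \ref{lemma:bound}, it is enough to show that the Fermat quartic $x_0^4+\dots+x_4^4=0$ is $2$-primary. The argument is a birational form of the inductive structure of Shioda and Katsura \cite{SK}; compare also \cite{CT}.

We apply Lemma \ref{lemma:transfer} to the group $\mu_4^5/\mu_4$. Its characters are the tuples $(a_0,\dots,a_4)\in(\Z/4)^5$ with sum zero. Such a tuple has either a zero entry or two entries with sum zero. Indeed, otherwise it would be $\pm(1,1,1,1,1)$ or a permutation of $\pm(1,1,1,1,2)$, and neither has sum zero. We work in the chart $x_4=1$, after permuting the coordinates.

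If $a_0=0$, the character is trivial on the subgroup that scales $x_0$, whose fixed field is $\C(x_1,x_2,x_3)$. If $a_0+a_1=0$, it is trivial on the subgroup that scales $x_0$ and $x_1$ by the same root of unity, whose fixed field is $\C(x_0/x_1,x_2,x_3)$. Both quotients are rational.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beauville} A. Beauville, A very general sextic double solid is not stably rational, Bull. Lond. Math. Soc. 48 (2016), 321--324.

\bibitem{BCSS} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer, Vari\'et\'es stablement rationnelles non rationnelles, Ann. of Math. 121 (1985), 283--318.

\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

\bibitem{CL} A. Chatzistamatiakis, M. Levine, Torsion orders of complete intersections, Algebra Number Theory 11 (2017), 1779--1835.

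\bibitem{CT} J.-L. Colliot-Th\'el\`ene, $\CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales, Algebr. Geom. 4 (2017), 597--602.

\bibitem{CTP} J.-L. Colliot-Th\'el\`ene, A. Pirutka, Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

\bibitem{Fulton} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.

\bibitem{vG} B. van Geemen, Half twists of Hodge structures of CM-type, J. Math. Soc. Japan 53 (2001), 813--833.

\bibitem{Isk} V. A. Iskovskikh, Birational automorphisms of three-dimensional algebraic varieties, J. Soviet Math. 13 (1980), 815--868.

\bibitem{IM} V. A. Iskovskikh, Yu. I. Manin, Three-dimensional quartics and counterexamples to the L\"uroth problem, Mat. Sb. 86 (1971), 140--166.

\bibitem{Kahn} B. Kahn, Torsion order of smooth projective surfaces, Comment. Math. Helv. 92 (2017), 839--857.

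\bibitem{Merkurjev} A. Merkurjev, Unramified elements in cycle modules, J. Lond. Math. Soc. 78 (2008), 51--64.

\bibitem{Mordell} L. J. Mordell, Diophantine Equations, Academic Press, 1969.

\bibitem{Roitman} A. A. Roitman, Rational equivalence of zero-dimensional cycles, Mat. Zametki 28 (1980), 85--90.

\bibitem{SK} T. Shioda, T. Katsura, On Fermat varieties, T\^ohoku Math. J. 31 (1979), 97--115.

\bibitem{Totaro} B. Totaro, Hypersurfaces that are not stably rational, J. Amer. Math. Soc. 29 (2016), 883--891.

\bibitem{TZ} Yu. Tschinkel, Z. Zhang, Universal torsors over quartic del Pezzo surfaces and stable rationality, arXiv:2608.20029.

\bibitem{V1} C. Voisin, Unirational threefolds with no universal codimension 2 cycle, Invent. Math. 201 (2015), 207--237.

\bibitem{V2} C. Voisin, On the universal $\CH_0$ group of cubic hypersurfaces, J. Eur. Math. Soc. 19 (2017), 1619--1653.

\bibitem{V3} C. Voisin, On the stable birational type of Fano threefolds, arXiv:2611.14417.

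\end{thebibliography}
\end{document}
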